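\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbt}{\mathbb{T}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Hysteresis for the Kuramoto-Sakaguchi equation with inertia]{Hysteresis and Landau damping for the Kuramoto-Sakaguchi equation with inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the bistability behind the hysteresis that Tanaka, Lichtenberg and Oishi predicted in 1997 for the mean-field Kuramoto model with inertia. The frequency density is smooth, even and unimodal; Gaussians and Lorentzians are included. For large inertia $m$ and no noise, the incoherent state and a partially locked state are both nonlinearly asymptotically stable at every coupling between $\kappa_0+o(1)$ and $\kappa_c\simeq m$, where $\kappa_0$ is Kuramoto's critical coupling. Both endpoints are sharp, and as $m\to\infty$ stable states fill the region under Kuramoto's bifurcation curve. For every inertia and noise strength we find the exact threshold of local nonlinear stability of incoherence, and without noise we show that the transition is discontinuous for every $m>0$. For nearly uniform frequencies, bistability holds at any given inertia and persists for all time under small noise. The main tool is a Wiener algebra estimate that gives nonlinear Landau damping for populations moving on limit cycles.
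\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}
Large groups of oscillators, such as fireflies, Josephson junctions and the generators of a power grid, adopt a common rhythm once they are coupled strongly enough. When the oscillators have inertia, the onset of the rhythm is abrupt, and the state of the group depends on its history. The standard model is
\begin{equation}\label{SDE}
d\theta^i_t=\omega^i_t\,dt,\qquad
m\,d\omega^i_t=\Big[-\omega^i_t+\nu^i+\frac{\kappa}{N}\sum_{j=1}^N\sin(\theta^j_t-\theta^i_t)\Big]dt+\sqrt{2\sigma}\,dB^i_t,
\end{equation}
with inertia $m>0$, coupling $\kappa>0$, noise strength $\sigma\ge0$ and independent Brownian motions $B^i$. The natural frequencies $\nu^i$ have a probability density $g$. Throughout the paper we assume that
\begin{equation}\label{G}
g\in\mathcal C^2(\bbr)\text{ is even and nonincreasing on }\bbr_+,\qquad |g^{(j)}(\nu)|\lesssim(1+|\nu|)^{-2-j},\quad j=0,1,2 .
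\end{equation}
The limit $N\to\infty$ is described by the inertial Kuramoto-Sakaguchi equation
\begin{equation}\label{FP}
\partial_tF+\omega\partial_\theta F+\frac1m\partial_\omega\Big(\big[-\omega+\nu+\kappa\Im(ze^{-i\theta})\big]F\Big)=\frac{\sigma}{m^2}\partial_\omega^2F,\qquad z(t):=\int e^{i\theta}\,dF(t).
\end{equation}
The datum $F^{in}$ is always a probability measure on $\bbt\times\bbr^2$ with $\nu$-marginal $g$, and the solution is the law of the associated McKean-Vlasov process. The interaction is bounded and Lipschitz, so this solution is unique and global. Moreover, for independent initial data with law $F^{in}$, the order parameter $r^N(t)=|N^{-1}\sum_je^{i\theta^j_t}|$ converges in probability to $|z(t)|$; see \cite{Sz}. The basic question is how
\[ r^\infty:=\lim_{t\to\infty}\lim_{N\to\infty}r^N(t) \]
depends on $\kappa$ and on the data.

For $m=\sigma=0$, Kuramoto \cite{Ku} predicted that $r^\infty=0$ if $\kappa<\kappa_0$ and $r^\infty=r_0(\kappa)$ if $\kappa>\kappa_0$. Here $r_0(\kappa)$ is the positive root of $r=R(\kappa r)$, and
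\[ \kappa_0:=\frac{2}{\pi g(0)},\qquad R(b):=\int_{-b}^b\sqrt{1-\nu^2/b^2}\,g(\nu)\,d\nu . \]
Tanaka, Lichtenberg and Oishi \cite{TLO1,TLO2} found, by simulations and an approximate self-consistency argument, that large inertia changes this picture. The transition becomes discontinuous, and incoherence and partial synchrony are both observed over a wide range of couplings. Olmi, Navas, Boccaletti and Torcini \cite{ONBT} observed many intermediate levels of synchrony in this range. Barr\'e and M\'etivier \cite{BM} concluded from a formal unstable manifold expansion that every $m>0$ makes the transition discontinuous. See also \cite{ABS,GE,GCR}.

The rigorous theory of \eqref{FP} with distributed frequencies has centered on the phase-homogeneous, or incoherent, solution
\[ M:=\frac{g(\nu)}{2\pi}\sqrt{\frac{m}{2\pi\sigma}}\,e^{-m(\omega-\nu)^2/2\sigma}\quad(\sigma>0),\qquad M:=\frac{g(\nu)}{2\pi}\,\delta(\omega-\nu)\quad(\sigma=0). \]
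Choi, Ha, Xiao and Zhang \cite{CHXZ} proved that $M$ attracts large data when the noise is strong, and they asked how its stability and instability depend on $\kappa$. Filbet and Kang \cite{FK} extended their theorem to a larger class of data. For $\sigma=0$ and analytic $g$, Chiba and Medvedev \cite{CM} identified the critical coupling and studied stability below it by the generalized spectral theory of the linearized operator; their bifurcation analysis assumes a center manifold. The recent onset theory of Kostin and Smirnov \cite{KS} leaves open whether a backward branch leads to hysteresis. Sufficient conditions for complete or partial locking at finite $N$ are given in \cite{BBOB,CHY}. For the first order model $m=0$, nonlinear Landau damping is known near incoherence \cite{D1,FGG} and near partially locked states \cite{D2,DFG}. To our knowledge, no state of \eqref{FP} containing both locked and drifting oscillators has been proved stable for any $m>0$. Such a result is needed to establish hysteresis for Gaussian or Lorentzian frequencies.

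To describe these states, let $\sigma=0$. If $z\equiv r>0$, each oscillator is a driven pendulum:
\begin{equation}\label{P}
m\ddot\theta+\dot\theta+b\sin\theta=\nu,\qquad b=\kappa r .
\end{equation}
For $|\nu|<b$ it has the sink $\theta_s(\nu)=\arcsin(\nu/b)$. It also has at most one \emph{running orbit}, that is, a periodic orbit on which $\dot\theta$ never vanishes. The sink and the running orbit can coexist.

\begin{definition}
A \emph{partially locked state} of amplitude $r>0$ and frequency $\nu_0$ is a probability measure $F_*$ with $\nu$-marginal $g$ and $\int e^{i\theta}dF_*=r$ that has the following form. Given $\nu$, the law of $(\theta,\omega-\nu_0)$ is a convex combination of the Dirac mass at the sink and the time average over the running orbit of \eqref{P}, with $\nu$ replaced by $\nu-\nu_0$. The weight $p(\nu)$ of the sink is the \emph{locking profile}.
\end{definition}

Such a state generates a solution of \eqref{FP} that rotates at speed $\nu_0$. We use the following notions of stability, in which $\|\rho\|_Y:=\|(1+\nu^2)^{1/2}\rho\|_{H^1(\bbr)}$.

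\begin{definition}\label{D1.2}
(a) $M$ is \emph{asymptotically stable} if, for each probability measure $\Lambda$ on $\bbr$ with a finite first moment, there are $\varepsilon_0,C>0$ with the following property. If, with $u=\omega-\nu$,
\[ F^{in}=\rho(\theta,u,\nu)\,\frac{d\theta}{2\pi}\Lambda(du)\,d\nu,\qquad \varepsilon:=\int\|\rho(\theta,u,\cdot)-g\|_Y\,\frac{d\theta}{2\pi}\Lambda(du)\le\varepsilon_0, \]
then $\sup_t|z|+\int_0^\infty|z|\,dt\le C\varepsilon$ and $F(t)\to M$ weakly.

(b) A partially locked state $F_*$ with $\nu_0=0$ is \emph{asymptotically stable} if there are $\varepsilon_0,C>0$ with the following property. Let $(\theta,\omega,\nu)$ have law $F_*$. Let $d:\bbt\times\bbr^2\to\bbr^2$ be a displacement field, possibly random but independent of $(\theta,\omega,\nu)$, with $\|d\|_{\mathcal C^1}\le\varepsilon\le\varepsilon_0$. If $F^{in}$ is the law of $((\theta,\omega)+d(\theta,\omega,\nu),\nu)$, then
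\[ \sup_{t\ge0}\big||z(t)|-r\big|+\int_0^\infty\big||z(t)|-r\big|\,dt\le C\varepsilon, \]
and $F(t)$ converges weakly to a rotation of $F_*$ by an angle at most $C\varepsilon$.
\end{definition}

No symmetry is imposed on the perturbations. Random constant fields $d$ give data that are smooth in $(\theta,\omega)$. With $\hat g(t)=\int e^{i\nu t}g\,d\nu$, we set
\begin{equation}\label{kc}
\Gamma(t):=e^{-\sigma(t-m(1-e^{-t/m}))},\qquad K_M(t):=\tfrac12(1-e^{-t/m})\Gamma(t)\hat g(t),\qquad \frac1{\kappa_c(m,\sigma)}:=\int_0^\infty K_M\,dt .
\end{equation}
The integral is positive by Lemma \ref{L3.1}. For $\sigma=0$,
\begin{equation}\label{kc0}
\frac{1}{\kappa_c(m,0)}=\frac{\pi g(0)}2-\frac m2\int_\bbr\frac{g(\nu)\,d\nu}{1+m^2\nu^2}\sim\frac1{2m}\int_\bbr\frac{g(0)-g(\nu)}{\nu^2}\,d\nu\quad\text{as }m\to\infty .
\end{equation}
For the standard Lorentzian, $\kappa_0=2$ and $\kappa_c(m,0)=2+2m$. Our main result is the following.

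\begin{theorem}[Hysteresis]\label{T1}
Let $\sigma=0$.
\begin{itemize}
\item[(i)] For every $\delta>0$ there is $m_0$ such that, for all $m\ge m_0$ and all $\kappa\ge\kappa_0+\delta$, there is an asymptotically stable partially locked state of amplitude $r>r_0(\kappa)-\delta$. If
\[ \kappa_0+\delta\le\kappa<\kappa_c(m,0), \]
then $M$ is asymptotically stable as well.
\item[(ii)] Let $\mathcal K$ be a compact subset of $\{(\kappa,r):\kappa>\kappa_0,\ 0<r<r_0(\kappa)\}$. For all large $m$ and every $(\kappa,r)\in\mathcal K$, there is an asymptotically stable partially locked state of amplitude $r$ at coupling $\kappa$.
\item[(iii)] For every $m>0$, there is no partially locked state if $\kappa<\kappa_0$, and none of amplitude $r>r_0(\kappa)$ if $\kappa>\kappa_0$.
\end{itemize}
\end{theorem}

The statement about $M$ comes from the next theorem. It shows that the right endpoint is sharp, and it answers the question of \cite{CHXZ} for local stability.

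\begin{theorem}[Threshold of incoherence]\label{T2}
Let $m>0$ and $\sigma\ge0$. If $\kappa<\kappa_c(m,\sigma)$, then $M$ is asymptotically stable. If $\kappa>\kappa_c(m,\sigma)$, there is $c>0$ such that, for every small $\varepsilon>0$, the solution with $F^{in}=(1+2\varepsilon\cos\theta)M$ satisfies $\sup_t|z(t)|\ge c$.
\end{theorem}

Two further results hold at arbitrary inertia.

\begin{theorem}[Discontinuous transition]\label{T3}
Let $\sigma=0$, $m>0$ and $\kappa_c=\kappa_c(m,0)$. There are $b_*>0$ and $\kappa_*<\kappa_c$ such that the following hold.
\begin{itemize}
\item[(i)] For $\kappa>\kappa_*$ there is a partially locked state with $r>b_*/\kappa$. For $\kappa\ge\kappa_c$, every partially locked state has $r>b_*/\kappa$.
\item[(ii)] For $\kappa_*<\kappa<\kappa_c$ there is a second one, and its amplitude satisfies $r\sim3(\kappa_c-\kappa)/(4mg(0)\kappa_c^3)$ as $\kappa\uparrow\kappa_c$.
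\end{itemize}
\end{theorem}

\begin{theorem}[Bistability with noise]\label{T4}
Let $m>0$ and $\operatorname{supp}g\subset[-\ell,\ell]$. Set $b_1=\ell\sqrt{1+m^2\ell^2}$ and $\kappa_1=b_1/R(b_1)$, and let $\kappa>\kappa_1$.
\begin{itemize}
\item[(i)] For $\sigma=0$, the fully locked state of amplitude $r_0(\kappa)$ is asymptotically stable.
\item[(ii)] For every $\delta>0$ there is $\varepsilon>0$ such that $0<\sigma\le\varepsilon$ and $F^{in}\{|\theta-\theta_s(\nu)|+|\omega|>\varepsilon\}\le\varepsilon$ imply $\sup_{t\ge0}||z(t)|-r_0(\kappa)|\le\delta$.
\item[(iii)] If also $\kappa<\kappa_c(m,0)$, then $M$ is asymptotically stable for all small $\sigma\ge0$. For each $m>0$, the interval $(\kappa_1,\kappa_c(m,0))$ is nonempty when $2\ell g(0)$ is close enough to $1$.
\end{itemize}
\end{theorem}

\begin{remark}
By hysteresis we mean the coexistence of stable states at the same coupling; we do not treat time-dependent $\kappa$. For general $g$ and small or moderate $m$, we do not prove that the large states of Theorem \ref{T3} are stable.
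\end{remark}

As in \cite{D1,D2,FGG}, we reduce stability to a Volterra equation for the order parameter, and as in \cite{D2,DFG} we remove the rotation symmetry by a moving frame. The estimates of \cite{D2,DFG} use the fact that the positive Fourier modes in $\theta$ form a closed system when $m=0$. This structure is lost with inertia. We instead follow each drifting oscillator, and regard its phase shift as a function of its mean frequency $\Omega$, measured in the Wiener algebra. Free rotation is an isometry of this algebra, so no derivative is lost and the nonlinear estimate closes in $L^1(dt)$. Analytic Fourier algebra norms were used along characteristics by Mouhot and Villani \cite{MV}. The spectral condition is delicate because the locked cluster is weakly damped: its resonances amplify a forcing by a factor up to $m^{1/2}$. We show that the response of the drifting oscillators is $O(m^{-1})$, which is small enough.

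The paper is arranged as follows. Section \ref{sec:2} collects facts on the pendulum and the phase mixing estimate. Section \ref{sec:3} proves Theorem \ref{T2}. Section \ref{sec:4} gives a nonlinear stability criterion for partially locked states, and Section \ref{sec:5} verifies it and proves Theorem \ref{T1}. Section \ref{sec:6} proves Theorems \ref{T3} and \ref{T4}, with one lemma deferred to Appendix \ref{app}. Section \ref{sec:7} lists open problems.

\medskip
\noindent{\bf Notation}: $\widetilde K(\lambda)=\int_0^\infty e^{-\lambda t}K(t)\,dt$ is the Laplace transform and $*$ is convolution on $\bbr_+$. We write $f_1\lesssim f_2$ for $f_1\le Cf_2$. The constants $C,c>0$ never depend on time or on the size of the perturbation.

\section{Preliminaries}\label{sec:2}

\subsection{The driven pendulum}
By the symmetry $(\theta,\nu)\mapsto(-\theta,-\nu)$ we may take $\nu>0$. A running orbit is then a graph $\omega=W(\theta)$, where $W$ is a positive periodic solution of
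\begin{equation}\label{W}
mWW'+W=\nu-b\sin\theta .
\end{equation}
Its mean frequency $\Omega$ and time average $\langle\cdot\rangle$ are given by
\[ \frac1\Omega=\frac1{2\pi}\int_\bbt\frac{d\theta}{W},\qquad\langle h\rangle=\frac\Omega{2\pi}\int_\bbt\frac{h}{W}\,d\theta . \]
Let $\theta=\Theta(\psi)$ be the inverse of $\psi=\Omega\int_0^\theta d\theta'/W$. Then $\Theta(\psi_0+\Omega t)$ solves \eqref{P}. The qualitative part of the next lemma is classical \cite{LHM}.

\begin{lemma}\label{L2.1}
\begin{itemize}
\item[(i)] There is at most one running orbit, and there is one if $\nu>b$. It exists on an open set of $(\nu,b)$, is analytic in $(\theta,\nu,b)$, and satisfies $\partial_\nu\Omega>0$.
\item[(ii)] $b\langle\sin\theta\rangle=\nu-\Omega>0$ and $b\langle\cos\theta\rangle=-m\langle W'^2\rangle\le0$.
\item[(iii)] If $4mb<1$ and a running orbit exists, then $|W'|\le2b$ and $\nu>b$.
\end{itemize}
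\end{lemma}
\begin{proof}
(i) Integration of \eqref{W} shows that $W$ has mean $\nu$ over $\bbt$. Distinct positive solutions do not cross, so there is at most one. If $\nu>b$, the period map sends $[\nu-b,\nu+b]$ into itself and has a fixed point. The linearization of \eqref{W} is $w\mapsto mv'+v/W$ with $v=Ww$. On periodic functions it is invertible, and its inverse preserves positivity. The implicit function theorem gives openness, analyticity and $\partial_\nu W>0$.

(ii) The first identity is the time average of \eqref{P}. The harmonic mean $\Omega$ of the nonconstant function $W$ is less than its mean $\nu$. Next, differentiate \eqref{W}:
\begin{equation}\label{Ric}
m(WW''+W'^2)+W'=-b\cos\theta .
\end{equation}
Dividing by $W$ and integrating gives the second identity.

(iii) At a maximum of $W'$, \eqref{Ric} gives $W'\le b$. Wherever $W'=-2b$, it gives $mWW''\ge b-4mb^2>0$. A periodic function cannot cross a level only upwards, and $W'$ vanishes somewhere, so $W'>-2b$. Thus $\nu-b\sin\theta=W(1+mW')>0$ for all $\theta$.
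\end{proof}

\begin{lemma}\label{L2.2}
There are absolute constants $\mu_0\in(0,1)$ and $C$ such that the running orbit exists whenever $\mu:=|b|/(\nu(1+m\nu))\le\mu_0$. Moreover $W$, $\Omega$ and $\Theta$ extend holomorphically to complex $b$ in this range, to torques $\nu'$ with $|\nu'-\nu|<\nu/2$, and to $|\Im\theta|<2$, $|\Im\psi|<1$. There they satisfy
\[ |W/\nu'-1|+|\Omega/\nu'-1|+|\Theta(\psi)-\psi|\le C\mu . \]
\end{lemma}
\begin{proof}
With $W=\nu'\sqrt{1+2Q}$, equation \eqref{W} becomes
\begin{equation}\label{Q}
(1+m\nu'\partial_\theta)Q=-\frac b{\nu'}\sin\theta+\big(1+Q-\sqrt{1+2Q}\big).
\end{equation}
Since $|\arg\nu'|\le\pi/6$, we have $|1+ikm\nu'|\ge c(1+|k|m\nu)$. The last bracket in \eqref{Q} is $O(Q^2)$. The contraction principle in the algebra with norm $\sum_ke^{2|k|}|Q_k|$ gives a solution of norm $O(\mu)$, holomorphic in the parameters. Hence $W/\nu'-1$, $\Omega/\nu'-1$ and $\psi(\theta)-\theta$ are $O(\mu)$ for $|\Im\theta|<2$. A second contraction inverts $\psi(\theta)$ for $|\Im\psi|<1$.
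\end{proof}

\subsection{Consequences of unimodality}
For $\xi>0$,
\begin{equation}\label{uni}
g(\xi-x)-g(\xi+x)\ge0\ \text{ for }x>0,\ \text{ and this function is not identically zero};
\end{equation}
otherwise $g$ would be periodic. The function $R(b)/b=\int_{-1}^1\sqrt{1-x^2}\,g(bx)\,dx$ is nonincreasing, with limits $1/\kappa_0$ and $0$. If it takes the same value at $b<b'$, then $g(bx)=g(b'x)$ for $|x|\le1$, so $g$ is constant on $[0,b']$ and the value is $1/\kappa_0$. Thus $r_0(\kappa)$ is well defined for $\kappa>\kappa_0$. It is continuous and nondecreasing, and it tends to $1$. For $r>0$, the sign of $R(\kappa r)-r$ is that of $r_0(\kappa)-r$.

\subsection{A phase mixing estimate}
Let $J$ be $\bbr$ or a closed half-line, and let $I$ range over the closed subintervals of $J$ of length $2$. The Wiener algebra $A(I)$ has the norm
\[ \|a\|_{A(I)}:=\inf\Big\{\|\alpha\|_{TV}:\ a(\Omega)=\int e^{i\Omega\tau}\alpha(d\tau)\text{ on }I\Big\}. \]
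It is a Banach algebra on which conjugation is an isometry, and
\[ \|a\|_{L^\infty(I)}\le\|a\|_{A(I)}\le C\|a\|_{\mathcal C^1(I)},\qquad\|e^{i\Omega t}\|_{A(I)}=1\quad\text{for all }t . \]
For $w(t,\Omega)$ of class $\mathcal C^1([0,T];A(I))$ for each $I$, we set
\[ \|w\|_{I,T}:=\|w(0)\|_{A(I)}+\int_0^T\|\partial_tw\|_{A(I)}\,dt,\qquad\tn{w}:=\sup_I\|w\|_{I,T}. \]
The Leibniz rule gives $\tn{vw}\le\tn v\,\tn w$. Expanding the exponential, we obtain
\begin{equation}\label{exp}
\tn{e^{ik\phi}-1-ik\phi_1}\le|k|\,\tn{\phi-\phi_1}+k^2\tn\phi^2e^{|k|\,\tn\phi}.
\end{equation}
For $h(\psi,\Omega)=\sum_kh_k(\Omega)e^{ik\psi}$ and $\beta>0$, let $[h]_\beta:=\sum_ke^{\beta|k|}\|h_k\|_{\mathcal C^1(J)}$. If $\psi_0$ and $t$ are real and $\|\phi\|_{A(I)}\le\beta/2$, a termwise estimate gives
\begin{equation}\label{comp}
\begin{aligned}
\|h(\psi_0+\Omega t+\phi)\|_{A(I)}&\le C[h]_\beta,\\
\|h(\psi_0+\Omega t+\phi)-h(\psi_0+\Omega t)\|_{A(I)}&\le C_\beta[h]_\beta\|\phi\|_{A(I)} .
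\end{aligned}
\end{equation}

\begin{lemma}\label{L2.3}
If $\rho\in Y$ is supported in $J$ and $k$ is a nonzero integer, then
\[ \int_0^T\Big|\int_J\rho(\Omega)e^{ik\Omega t}w(t,\Omega)\,d\Omega\Big|\,dt\le C\|\rho\|_Y\tn w \]
with an absolute constant $C$.
\end{lemma}
\begin{proof}
Write $\rho=\sum_j\rho_j$, using the integer translates of a smooth cutoff supported in $[-1,1]$. Each $\rho_j$ is supported in some $I$. By the Cauchy-Schwarz inequality,
$\sum_j\|\hat\rho_j\|_{L^1}\lesssim\sum_j\|\rho_j\|_{H^1}\lesssim\|\rho\|_Y$.
If $\alpha$ represents $a$ on $I$, then $\int\rho_jae^{ik\Omega t}d\Omega=\int\hat\rho_j(kt+\tau)\,\alpha(d\tau)$. This function of $t$ therefore has $L^1(\bbr)$ norm at most $\|\hat\rho_j\|_{L^1}\|a\|_{A(I)}$. Write $w(t)=w(0)+\int_0^t\partial_sw(s)\,ds$, apply this bound to $a=w(0)$ and to each $a=\partial_sw(s)$, integrate in $s$ and sum over $j$.
\end{proof}

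We also use the Paley-Wiener theorem \cite[Chapter 2, Theorem 4.1]{GLS}. If $K\in L^1(\bbr_+)$ is matrix valued and $\det(\mathrm{Id}-\kappa\widetilde K(\lambda))\ne0$ for $\Re\lambda\ge0$, then $(\mathrm{Id}-\kappa\widetilde K)^{-1}-\mathrm{Id}$ is the Laplace transform of an integrable function. Consequently
\begin{equation}\label{PW}
\|\zeta\|_{L^q(0,T)}\le C\|\zeta-\kappa K*\zeta\|_{L^q(0,T)},\qquad q=1,\infty,\quad T>0 .
\end{equation}

\section{Phase-homogeneous solution: Proof of Theorem \ref{T2}}\label{sec:3}

\begin{lemma}\label{L3.1}
We have $\widetilde K_M(0)>0$. In $\Re\lambda\ge0$, the function $1-\kappa\widetilde K_M$ has no zero if $\kappa<\kappa_c$. If $\kappa>\kappa_c$, it has exactly one zero $\lambda_0$, which is simple and positive.
\end{lemma}
\begin{proof}
This is a Nyquist argument; the sign computation is that of \cite{CM} for $\sigma=0$ and of \cite{KS} for $\sigma>0$. By \eqref{G}, $K_M\in L^1$. Since $g$ is even,
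\[ -\Im\widetilde K_M(i\xi)=\frac12\int_0^\infty S(x)\big(g(\xi-x)-g(\xi+x)\big)dx,\qquad S(x):=\int_0^\infty(1-e^{-t/m})\Gamma(t)\sin xt\,dt . \]
For $\sigma=0$ the last integral is an Abel limit, equal to $1/(x(1+m^2x^2))$. For $\sigma>0$ we have $(1-e^{-t/m})\Gamma=-\Gamma'/\sigma$, so $S(x)=(x/\sigma)\int_0^\infty\Gamma\cos xt\,dt$. The function $\Gamma(|t|)$ is positive definite by \eqref{OU} below. Hence $S\ge0$ on $\bbr_+$, and $S>0$ almost everywhere there by analyticity.

By \eqref{uni}, $\Im\widetilde K_M(i\xi)$ has the sign of $-\xi$. Thus the curve $1-\kappa\widetilde K_M(i\xi)$ meets the real axis only at $\xi=0$ and at $\xi=\pm\infty$, where it equals $1$. By the argument principle there is no zero if $\kappa\widetilde K_M(0)<1$, and exactly one, necessarily real, if $\kappa\widetilde K_M(0)>1$. Finally, $\widetilde K_M(\lambda)\sim1/(2m\lambda^2)$ as $\lambda\to+\infty$, so a zero exists for large $\kappa$. This forces $\widetilde K_M(0)>0$.
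\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take the data of Definition \ref{D1.2}(a). Let $\theta_0$ be uniform, let $u_0$ have law $\Lambda$, and let $B$ be a Brownian motion, all independent. Solve $m\,du=-u\,dt+\sqrt{2\sigma}\,dB$ from $u_0$, and put $V(t)=\int_0^tu\,ds$. If $\Lambda$ is the centered Gaussian law of variance $\sigma/m$, a variance computation gives
\begin{equation}\label{OU}
\bbe\,e^{i(V(t)-V(s))}=\Gamma(t-s),\qquad t\ge s .
\end{equation}
For general $\Lambda$, \eqref{OU} holds up to $O(e^{-s/m})$, because $u_0$ contributes $m(e^{-s/m}-e^{-t/m})u_0$ to the increment.

The phase of an oscillator is $\theta^0+\phi$, where $\theta^0(t)=\theta_0+\nu t+V(t)$ and
\[ m\ddot\phi+\dot\phi=\kappa\Im\big(ze^{-i\theta^0}e^{-i\phi}\big),\qquad\phi(0)=\dot\phi(0)=0 . \]
Let $\phi_1$ solve the same problem without the factor $e^{-i\phi}$. Since $\bbe\, e^{i\theta^0}=0$, we have $z=\mathcal I_1+\mathcal I_2+\mathcal I_3$, with
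\[ \mathcal I_1=\bbe\!\int(\rho-g)e^{i\theta^0}e^{i\phi}d\nu,\quad\mathcal I_2=\bbe\!\int ge^{i\theta^0}i\phi_1\,d\nu,\quad\mathcal I_3=\bbe\!\int ge^{i\theta^0}(e^{i\phi}-1-i\phi_1)\,d\nu \]
and $\rho=\rho(\theta_0,u_0,\nu)$. Put $\X(t)=\int_0^t|z|\,ds$. Pointwise,
\begin{equation}\label{pt}
|\phi|\le\kappa\X,\qquad|\phi-\phi_1|\le\kappa^2\X^2,\qquad|z|\le C\varepsilon+\kappa\X .
\end{equation}

\noindent$\bullet$ (Linear term): Averaging over $\theta_0$ gives
\[ \mathcal I_2(t)=\frac\kappa2\int_0^t(1-e^{-(t-s)/m})\,\hat g(t-s)\,\bbe\,e^{i(V(t)-V(s))}\,z(s)\,ds . \]
Hence $\|\mathcal I_2-\kappa K_M*z\|_{L^1(0,T)}\lesssim\int_0^Te^{-s/m}|z|\,ds$.

\noindent$\bullet$ (Nonlinear terms): Fix $(\theta_0,u_0,B)$, and use the norms of Section \ref{sec:2} with $\Omega=\nu$ and $J=\bbr$. Since $V$ does not depend on $\nu$, we have $\|e^{\pm i\theta^0}\|_{A(I)}=1$. The kernel $m^{-1}e^{-t/m}$ has integral one, so
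$\|\phi\|_{I,T}\le\kappa\X(T)\exp\|\phi\|_{I,T}$.
If $\kappa\X(T)\le1/4$, continuity in $T$ gives $\tn\phi\le2\kappa\X(T)$, and then $\tn{\phi-\phi_1}\lesssim\X(T)^2$. We apply Lemma \ref{L2.3} and \eqref{exp}, and take expectations:
\[ \|\mathcal I_1\|_{L^1(0,T)}\lesssim\varepsilon,\qquad\|\mathcal I_3\|_{L^1(0,T)}\lesssim\X(T)^2 . \]

\noindent$\bullet$ (Stability): Let $\kappa<\kappa_c$. By Lemma \ref{L3.1} and \eqref{PW},
\[ \X(T)\le C\Big(\varepsilon+\X(T)^2+\int_0^Te^{-s/m}|z|\,ds\Big). \]
Fix $T_1$ with $Ce^{-T_1/m}\le1/2$. By \eqref{pt} and Gronwall's lemma, $\X(T_1)\lesssim\varepsilon$. Thus $\X(T)\lesssim\varepsilon+\X(T)^2$ as long as $\kappa\X(T)\le1/4$. For small $\varepsilon$, continuity gives $\X(\infty)\lesssim\varepsilon$, and \eqref{pt} gives $\sup|z|\lesssim\varepsilon$.

It follows that $\phi(t)$ converges and $\dot\phi(t)\to0$ pointwise. By the Riemann-Lebesgue lemma in $\nu$, the Fourier transform of $F(t)$ tends to zero at each nonzero mode in $\theta$. The law of $(u+\dot\phi,\nu)$ tends to the product of $g$ and the centered Gaussian law of variance $\sigma/m$. Therefore $F(t)\to M$ weakly.

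\noindent$\bullet$ (Instability): Let $\kappa>\kappa_c$ and $F^{in}=(1+2\varepsilon\cos\theta)M$. Now \eqref{OU} is exact, and \eqref{pt} gives
\[ z-\kappa K_M*z=\varepsilon\Gamma\hat g+O(\varepsilon\X+\X^2). \]
The quotient $(1-\kappa\widetilde K_M)/(\lambda-\lambda_0)$ is the Laplace transform of the integrable function $\kappa\int_t^\infty e^{\lambda_0(t-s)}K_M(s)\,ds$. Applying the Paley-Wiener theorem to $(\lambda+1)$ times this quotient, we find
\[ (1-\kappa\widetilde K_M)^{-1}=\Big(1+\frac{1+\lambda_0}{\lambda-\lambda_0}\Big)(1+\widetilde L),\qquad L\in L^1,\quad1+\widetilde L(\lambda_0)\ne0 . \]
The Laplace transform of $\Gamma\hat g$ at $\lambda_0$ is positive, because $\Gamma(|t|)\hat g(t)$ is the Fourier transform of an even probability measure. Put $\eta(t)=\varepsilon e^{\lambda_0t}$. As long as $|z|\le C_1\eta$, we obtain
\[ z=c_1\eta+O(\varepsilon)+O(C_1^2\eta^2),\qquad c_1\ne0 . \]
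For a large fixed $C_1$, the bound $|z|\le C_1\eta$ therefore persists until $\eta$ reaches a small constant $\eta_0$ independent of $\varepsilon$. At that time $|z|\ge|c_1|\eta_0/2$, provided $\varepsilon$ is small.
\end{proof}

\section{A priori estimates near a partially locked state}\label{sec:4}
In this section $\sigma=0$ and $m>0$ is arbitrary. We call a partially locked state $F_*$ with $\nu_0=0$ \emph{separated} if $(1-p)g\in Y$ and there are $\nu_1>0$ and $\nu_2<b$ such that
\[ pg=0\ \text{ for }|\nu|>\nu_2,\qquad(1-p)g=0\ \text{ for }|\nu|<\nu_1, \]
and running orbits exist for all $|\nu|\ge\nu_1$. Both populations then stay away from the bifurcations of the pendulum. Thanks to the coexistence of sink and running orbit, this is possible even when $g>0$ everywhere.

\subsection{Moving frame and stability criterion}
Given a solution of \eqref{FP}, define $\gamma(t)$ and $\zeta=\zeta_1+i\zeta_2$ by
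\[ m\ddot\gamma+\dot\gamma=2\kappa\Im(ze^{-i\gamma}),\quad\gamma(0)=\dot\gamma(0)=0,\qquad\zeta:=ze^{-i\gamma}-r . \]
We identify $\mathbb C$ with $\bbr^2$. After replacing $\theta$ by $\theta-\gamma$, each oscillator satisfies
\begin{equation}\label{frame}
m\ddot\theta+\dot\theta+b\sin\theta=\nu+\kappa\,\zeta\cdot\mathbf e(\theta),\qquad\mathbf e=(e_1,e_2):=(-\sin\theta,\ \cos\theta-2),
\end{equation}
and $r+\zeta$ is the mean of $e^{i\theta}$. Let $K(t)$ be the real $2\times2$ matrix with columns
\[ K_j(t):=\int ie^{i\theta(t)}x_j(t)\,dF_*,\qquad j=1,2 . \]
Here $\theta(t)$ is the trajectory of \eqref{P} starting from the point of integration, and
\[ m\ddot x_j+\dot x_j+b\cos\theta(t)\,x_j=0,\qquad x_j(0)=0,\quad m\dot x_j(0)=e_j(\theta(0)). \]
By Duhamel's formula and the invariance of $F_*$, the linear response of the mean of $e^{i\theta}$ to the forcing in \eqref{frame} is $\kappa K*\zeta$. We write $K=K^{lock}+K^{run}$ for the contributions of the two populations.

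\begin{theorem}\label{T4.1}
If $F_*$ is separated, then $K\in L^1(\bbr_+)$. If in addition
\begin{equation}\label{Pen}
\det\big(\mathrm{Id}-\kappa\widetilde K(\lambda)\big)\ne0\qquad\text{for }\Re\lambda\ge0,
\end{equation}
then $F_*$ is asymptotically stable.
\end{theorem}

\subsection{Coordinates for the running oscillators}
We treat $\nu\ge\nu_1$; the range $\nu\le-\nu_1$ is symmetric. Use Lemma \ref{L2.1} on compact sets, and Lemma \ref{L2.2} with Cauchy's estimates for large $\nu$. They show that $\partial_\nu\Omega$ and $\Theta'=\partial_\psi\Theta$ are bounded below, and that the first and second derivatives of $W$, $\Omega$, $\Theta$ and $\Theta^{-1}$ are bounded. They also show that $\Theta-\psi$ and $\partial_\nu\Theta$ are bounded and holomorphic in a fixed strip.

We may therefore take $\Omega\in J:=[\Omega(\nu_1),\infty)$ as the variable in place of $\nu$. The density defined by $\rho\,d\Omega=(1-p)g\,d\nu$ is supported in $J$ and belongs to $Y$. For some $\beta>0$, the functions
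\[ e^{i\Theta}=:\sum_kc_k(\Omega)e^{ik\psi},\qquad a:=\Theta'^{-2},\qquad\mathbf n:=\Theta'\,\mathbf e(\Theta),\qquad q:=m\Theta''\Theta'^{-3} \]
have finite norm $[\,\cdot\,]_\beta$.

\begin{lemma}\label{L4.1}
In the global coordinates $\psi=\Theta^{-1}(\theta)$ and $y=\Theta'(\psi)(\dot\theta-W(\theta))$, equation \eqref{frame} reads
\begin{equation}\label{py}
\dot\psi=\Omega+a(\psi)y,\qquad m\dot y+y=\kappa\,\zeta\cdot\mathbf n(\psi)+q(\psi)y^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $v=\dot\psi-\Omega$. Since $W(\Theta)=\Omega\Theta'$, we have $y=\Theta'^2v$. Subtracting $m\Omega^2\Theta''+\Omega\Theta'+b\sin\Theta=\nu$ from \eqref{frame} gives
\[ m\Theta'\dot v+m\Theta''(2\Omega v+v^2)+\Theta'v=\kappa\,\zeta\cdot\mathbf e . \]
Multiply by $\Theta'$ and use $\dot y=\Theta'^2\dot v+2\Theta'\Theta''(\Omega+v)v$.
\end{proof}

Let $\psi_0$ be uniform on $\bbt$. Linearizing \eqref{py}, we see that this half-line contributes to $K_j^{run}$ the amount
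\begin{equation}\label{Krun}
\bbe\int_J\rho\,(\partial_\psi e^{i\Theta})(\psi_0+\Omega t)\,\phi^j(t)\,d\Omega,\qquad\phi^j(t):=\frac{n_j(\psi_0)}m\int_0^te^{-s/m}a(\psi_0+\Omega s)\,ds .
\end{equation}
We have $\tn{\phi^j}\le C[n_j]_\beta[a]_\beta$, and $\partial_\psi e^{i\Theta}$ has no zero mode. By Lemma \ref{L2.3}, the $L^1(\bbr_+)$ norm of \eqref{Krun} is at most
\begin{equation}\label{tri}
C\|\rho\|_Y\,[\partial_\psi e^{i\Theta}]_\beta\,[n_j]_\beta\,[a]_\beta,
\end{equation}
with $C$ independent of $m$. The kernel $K^{lock}$ decays exponentially, since $\nu_2<b$. Hence $K\in L^1$.

\subsection{Proof of Theorem \ref{T4.1}}
Take the data of Definition \ref{D1.2}(b). Put $\X(T)=\int_0^T|\zeta|\,dt$ and $\delta=\varepsilon+\X(T)$. We claim that, as long as $\delta$ is below a fixed small constant,
\begin{equation}\label{claim}
\|\zeta-\kappa K*\zeta\|_{L^1(0,T)}\lesssim\varepsilon+\delta^2 .
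\end{equation}

\noindent$\bullet$ (Estimate A: locked oscillators): The deviation $x=\theta-\theta_s$ has initial data of size $\varepsilon$ and satisfies
\[ m\ddot x+\dot x+b\cos\theta_s\,x=\kappa\,\zeta\cdot\mathbf e(\theta_s)+O(x^2+|\zeta||x|). \]
The operator on the left is exponentially stable, uniformly for $|\nu|\le\nu_2$. Duhamel's formula and continuity show that $(x,\dot x)$ is $O(\delta)$ in $L^1\cap L^\infty(0,T)$. Let $x^{lin}$ solve the equation with zero data and no remainder. Then $\|x-x^{lin}\|_{L^1(0,T)}\lesssim\varepsilon+\delta^2$, and so
\[ \|e^{i\theta}-e^{i\theta_s}(1+ix^{lin})\|_{L^1(0,T)}\lesssim\varepsilon+\delta^2 . \]
The integral of $ie^{i\theta_s}x^{lin}$ over this population is $\kappa K^{lock}*\zeta$.

\noindent$\bullet$ (Estimate B: phase shifts): Label a running oscillator by its unperturbed phase $\psi_0$ and by the field $d$. These labels are independent of $\Omega$. Fix them and write $\psi=\psi_0+\Omega t+\phi(t,\Omega)$. The bounds on $W$ and $\Theta$ show that $\phi(0)$ and $y(0)$ are $O(\varepsilon)$ in $\mathcal C^1(J)$. By smooth dependence on parameters, $\phi$ and $y$ belong to $\mathcal C^1([0,T];\mathcal C^1(I))$ for each $I$. Set
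\[ \mathcal E_I(T):=\|\phi\|_{I,T}+\sup_{t\le T}\|y\|_{A(I)}+\int_0^T\|y\|_{A(I)}\,dt . \]
While $\mathcal E_I\le\beta/2$, \eqref{py} and \eqref{comp} give $\mathcal E_I\lesssim\delta+\mathcal E_I^2$. By continuity, $\mathcal E_I(T)\lesssim\delta$, uniformly in $I$ and in the labels.

Let $(\phi_1,y_1)$ solve, with zero data,
\[ \dot\phi_1=a(\psi_0+\Omega t)y_1,\qquad m\dot y_1+y_1=\kappa\,\zeta\cdot\mathbf n(\psi_0+\Omega t). \]
By \eqref{comp}, the source in the equation for $y-y_1$ has $A(I)$ norm $O(|\zeta|\,\|\phi\|_{A(I)}+\|y\|_{A(I)}^2)$. Thus $\int_0^T\|y-y_1\|_{A(I)}dt\lesssim\varepsilon+\delta^2$. Using \eqref{comp} again in the equation for $\phi-\phi_1$, we conclude that
\begin{equation}\label{shift}
\tn\phi\lesssim\delta,\qquad\tn{\phi-\phi_1}\lesssim\varepsilon+\delta^2 .
\end{equation}

\noindent$\bullet$ (Estimate C: phase mixing): The running oscillators contribute to $r+\zeta$ the amount
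\[ \bbe\sum_ke^{ik\psi_0}\int_J\rho\,c_ke^{ik\Omega t}\Big[1+ik\phi_1+\big(e^{ik\phi}-1-ik\phi_1\big)\Big]d\Omega . \]
The first term is their contribution to $r$, and the second is their contribution to $\kappa K*\zeta$. The third vanishes for $k=0$. By Lemma \ref{L2.3}, \eqref{exp} and \eqref{shift}, its $L^1(0,T)$ norm is at most
\[ C(\varepsilon+\delta^2)\sum_kk^2e^{C\delta|k|}\|c_k\|_{\mathcal C^1(J)}\lesssim\varepsilon+\delta^2 . \]
Together with Estimate A, this proves \eqref{claim}.

\medskip
By \eqref{Pen} and \eqref{PW}, $\X(T)\lesssim\varepsilon+(\varepsilon+\X(T))^2$. For small $\varepsilon$, continuity gives $\X(\infty)\lesssim\varepsilon$. The uniform bounds on $x$ and $\phi$ then give $\sup|\zeta|\lesssim\varepsilon$. Since $||z|-r|\le|\zeta|$, the bounds of Definition \ref{D1.2}(b) follow.

The equation $m\ddot\gamma+\dot\gamma=2\kappa\zeta_2$ shows that $\dot\gamma\to0$ and $\gamma\to2\kappa\int_0^\infty\zeta_2\,dt=O(\varepsilon)$. For each oscillator, $x$, $\dot x$ and $y$ are integrable with integrable derivatives, so they tend to zero, and $\phi$ converges. A bounded Lipschitz test function, restricted to the running orbits, is a uniform limit of trigonometric polynomials in $\psi$. The Riemann-Lebesgue lemma in $\Omega$ removes their nonzero modes. Hence, in the moving frame, $F(t)\to F_*$ weakly. \qed

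\section{Spectral estimates: Proof of Theorem \ref{T1}}\label{sec:5}
Measuring time in units of $1/b$ replaces $(b,m,\kappa,g)$ by $(1,\bar m,1/r,g_b)$, where $\bar m=mb$ and $g_b(x)=bg(bx)$. It preserves \eqref{Pen}, which becomes $\det(r\,\mathrm{Id}-\widetilde K)\ne0$. We use these units in the next lemma and in the proof of Proposition \ref{P5.1}. Write $x=\sin\theta_s=\nu/b$ and $c_x=\sqrt{1-x^2}$.

\begin{lemma}\label{L5.1}
Suppose that the density $G(x)$ of locked oscillators is $\mathcal C^1$, even, nonincreasing on $\bbr_+$, supported in $[-a_2,a_2]$ with $a_2<1$, and has mass in $[G_0,1]$ with $G_0>0$. Let $r_L=\int c_xG\,dx$. Then $r_L\mathrm{Id}-\widetilde K^{lock}(\lambda)$ is invertible for $\Re\lambda\ge0$, and its inverse has norm at most $C(a_2,G_0)(1+\bar m^{1/2})$.
\end{lemma}
\begin{proof}
Put $s=\bar m\lambda^2+\lambda$. Then $\widetilde K^{lock}_j=\int ie^{i\theta_s}e_j(\theta_s)(s+c_x)^{-1}G\,dx$, where $ie^{i\theta_s}$ stands for the vector $(-x,c_x)$. The off-diagonal entries vanish by parity. Hence $r_L\mathrm{Id}-\widetilde K^{lock}=\operatorname{diag}(D_1,D_2)$, with
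\[ D_1=r_L-\int\frac{x^2G}{s+c_x}\,dx,\qquad D_2=(s+2)\int\frac{c_xG}{s+c_x}\,dx . \]
Let $c_*=\sqrt{1-a_2^2}$. Since $(xc_x)'=c_x-x^2/c_x$ and $-xG'\ge0$,
\[ \Delta:=D_1|_{s=0}=-\int xc_xG'\,dx\ge c_*G_0,\qquad\Delta\le r_L\le1 . \]
Put $s_0=c_*\Delta/4$. For $\Re\lambda\ge0$ we have $\Re s\ge-\bar m(\Im\lambda)^2$ and $|\Im s|\ge|\Im\lambda|$. Therefore
\begin{equation}\label{par}
\text{either}\quad\Re s\ge-s_0\qquad\text{or}\quad|\Im s|\ge\sqrt{s_0/\bar m}.
\end{equation}

\noindent$\bullet$ (Estimate of $D_1$): In the first case of \eqref{par}, $|s+c_x|\ge(1-\Delta/4)c_x$, so
\[ |D_1|\ge r_L-\frac{r_L-\Delta}{1-\Delta/4}\ge\frac\Delta2 . \]
In the second case we may assume $|D_1|\le r_L/2$. The Cauchy-Schwarz inequality then gives $\int x^2|s+c_x|^{-2}G\,dx\ge r_L^2/4$. Thus $|\Im D_1|\ge|\Im s|\,r_L^2/4\ge c\,\bar m^{-1/2}$.

\noindent$\bullet$ (Estimate of $D_2$): Let $s_*$ be the point of $[-1,-c_*]$ nearest to $s$, and put $d_*=|s-s_*|$. By convexity, $\Re[(s-s_*)\overline{(s+c_x)}]\ge d_*^2$ on the support of $G$. Multiplying the integral in $D_2$ by $s-s_*$ and taking real parts, we get
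\[ |D_2|\ge\frac{r_L\,|s+2|\,d_*}{(1+|s|)^2}. \]
The numbers $|s+2|$ and $d_*$ have sum at least $1$, and both are at least $|s|-2$. By \eqref{par}, both are also at least $\min(c_*/2,\sqrt{s_0/\bar m})$. Hence $|D_2|\ge c\min(1,\bar m^{-1/2})$.
\end{proof}

Fix $0<a_1<a_2<1$ and $L>0$. By a \emph{cutoff} we mean an even function $P$, nonincreasing on $\bbr_+$, with $P=1$ on $[0,a_1]$, $P=0$ on $[a_2,\infty)$ and $\|P\|_{\mathcal C^2}\le L$. Put $r_L(b,P)=\int c_xPg_b\,dx$.

\begin{proposition}\label{P5.1}
Let $b_0>0$. There are $m_0$ and $C$, depending only on $g,a_1,a_2,L,b_0$, such that the following holds for all $m\ge m_0$, all $b\ge b_0$ and every cutoff $P$. Running orbits exist for $|\nu|\ge a_1b$. The mean $r=r(b,P)$ of $e^{i\theta}$ for the profile $p(\nu)=P(\nu/b)$ is positive and continuous in $(b,P)$, and
\[ |r(b,P)-r_L(b,P)|\le C/m . \]
At coupling $\kappa=b/r$, this profile gives an asymptotically stable partially locked state.
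\end{proposition}
\begin{proof}
For $|x|\ge a_1$, the parameter of Lemma \ref{L2.2} satisfies $\mu\le1/(\bar mx^2)$. So for large $\bar m$ the running orbits exist, and Cauchy's estimates give, with $\beta=1/2$,
\begin{equation}\label{near}
[e^{i\Theta}-e^{i\psi}]_\beta+[\partial_\psi(e^{i\Theta}-e^{i\psi})]_\beta+[a-1]_\beta+[n_j-e_j]_\beta+\|\Omega(x)-x\|_{\mathcal C^3}\le C/\bar m .
\end{equation}
In particular $|c_0|\le C/\bar m$, so $|r-r_L|\le C/\bar m$. The number $r$ is real by symmetry and continuous by dominated convergence. It is positive for large $m$, since $G=Pg_b$ has mass at least $G_0=\int_{|\nu|\le a_1b_0}g\,d\nu$. We thus have a separated partially locked state, and it remains to check \eqref{Pen}.

By \eqref{G}, $|g_b^{(j)}(x)|\le Cb_0^{-1}|x|^{-2-j}$ for $j\le2$. Hence $\|\rho\|_Y+\|\rho\|_{H^2}\le C$. The expression \eqref{Krun} is linear in each of $\partial_\psi e^{i\Theta}$, $n_j$ and $a$. By \eqref{tri} and \eqref{near}, replacing them by $ie^{i\psi}$, $e_j$ and $1$ changes it by $O(1/\bar m)$ in $L^1(\bbr_+)$. The result of the replacement is
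\[ \bbe\big[ie^{i\psi_0}e_j(\psi_0)\big]\,(1-e^{-t/\bar m})\,\hat\rho(t), \]
whose $L^1$ norm is at most $C\bar m^{-1}\int_0^\infty t|\hat\rho|\,dt\le C\bar m^{-1}\|\rho\|_{H^2}$. Therefore $\|K^{run}\|_{L^1}\le C/\bar m$, and
\[ r\,\mathrm{Id}-\widetilde K=r_L\mathrm{Id}-\widetilde K^{lock}+O(1/\bar m)\qquad\text{uniformly for }\Re\lambda\ge0 . \]
By Lemma \ref{L5.1}, this matrix is invertible once $\bar m\ge mb_0$ is large. Theorem \ref{T4.1} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(i) The statement on $M$ is Theorem \ref{T2}. Since $r_0$ is continuous and has a limit at infinity, we can fix a small $\eta>0$ such that, for every $\kappa\ge\kappa_0+\delta$, the number $\kappa'=(1-2\eta)\kappa$ satisfies
\[ \kappa'\ge\kappa_0+\delta/2,\qquad(1-2\eta)r_0(\kappa')>r_0(\kappa)-\delta . \]
Let $b_0=(\kappa_0+\delta/2)\,r_0(\kappa_0+\delta/2)$, and take a cutoff $P$ with $a_1=1-\eta$. The function $c_xg_b(x)$ is nonincreasing in $|x|$, so $r_L(b,P)\ge(1-\eta)R(b)$. Also $R(b)\ge R(b_0)$ for $b\ge b_0$. For large $m$, Proposition \ref{P5.1} therefore gives $r(b,P)\ge(1-2\eta)R(b)$ for all $b\ge b_0$.

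At $b'=\kappa'r_0(\kappa')\ge b_0$ we have $\kappa r(b',P)\ge\kappa'R(b')=b'$, whereas $\kappa r(b,P)<b$ for $b>\kappa$. Hence $\kappa r(b,P)=b$ for some $b\ge b'$. The corresponding state is stable, and its amplitude is $b/\kappa\ge(1-2\eta)r_0(\kappa')>r_0(\kappa)-\delta$.

(ii) Let $(\kappa,r)\in\mathcal K$ and $b=\kappa r$, so that $0<r<R(b)$. Choose a cutoff $P$ with $r_L(b,P)>r$. Put $P_\tau(x)=P(x/\tau)$, and choose $\tau_0\in(0,1)$ with $r_L(b,P_{\tau_0})<r$. The $P_\tau$ with $\tau_0\le\tau\le1$ are cutoffs with common constants. For large $m$, Proposition \ref{P5.1} and the intermediate value theorem give $\tau$ with $r(b,P_\tau)=r$, and this state is stable. The same choices work in a neighborhood of $(\kappa,r)$, and $\mathcal K$ is compact.

(iii) By Lemma \ref{L2.1}(ii), running oscillators contribute nonpositively to $r$. So any partially locked state satisfies
\[ r\le\int_{-b}^b\sqrt{1-\nu^2/b^2}\,g(\nu+\nu_0)\,d\nu\le R(b),\qquad b=\kappa r, \]
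where the second step is the Hardy-Littlewood rearrangement inequality. Since $R(b)\le b/\kappa_0$, this forces $\kappa\ge\kappa_0$. For $\kappa>\kappa_0$ it forces $r\le r_0(\kappa)$.
\end{proof}

\section{Arbitrary inertia: Proofs of Theorems \ref{T3} and \ref{T4}}\label{sec:6}

\subsection{States of small amplitude}
Let $\mathcal R(b)$ be the mean of $e^{i\theta}$ for $\nu_0=0$ and $p=\mathbf 1_{(-b,b)}$. It is real and continuous on $(0,\infty)$, and $|\mathcal R|\le1$.

\begin{lemma}\label{L6.1}
For fixed $m>0$, we have $\dfrac{\mathcal R(b)}b=\dfrac1{\kappa_c(m,0)}+\dfrac43\,mg(0)\,b+o(b)$ as $b\downarrow0$.
\end{lemma}
\begin{proof}
Let $4mb<1$. By Lemma \ref{L2.1}(ii),
\begin{equation}\label{Rb}
\frac{\mathcal R(b)}b=\frac{R(b)}b-2m\int_b^\infty\Big[\frac1{2(1+m^2\nu^2)}+E\Big]g\,d\nu,\qquad E(\nu,b):=\frac{\langle W'^2\rangle}{b^2}-\frac1{2(1+m^2\nu^2)} .
\end{equation}
By Lemma \ref{L2.2}, $E$ is holomorphic in $b$ and uniformly bounded for $|b|<\mu_0\nu$. It is even in $b$, by the shift $\theta\mapsto\theta+\pi$. It vanishes at $b=0$, since \eqref{Q} gives $W=\nu-b(1+m\nu\partial_\theta)^{-1}\sin\theta+O(b^2)$. The Schwarz lemma yields $|E|\le Cb^2/\nu^2$ for $b<\mu_0\nu$. By Lemma \ref{L2.1}(iii), this bound extends to all $\nu>b$.

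Now fix $x>1$, put $\nu=bx$ and $v=\sqrt{x^2-1}$, and let $b\to0$. Then $W/b=(x-\sin\theta)/(1+mW')\to x-\sin\theta$ uniformly. Its derivative $W'/b$ is bounded, so it converges weakly to $-\cos\theta$. Multiplying \eqref{Ric} by $W'$ and averaging gives $\langle W'^2\rangle+m\langle W'^3\rangle=-b\langle W'\cos\theta\rangle$. Hence
\[ E(bx,b)\to\frac v{2\pi}\int_\bbt\frac{\cos^2\theta\,d\theta}{x-\sin\theta}-\frac12=v(x-v)-\frac12=-\frac{(x-v)^2}2 . \]
The substitution $x=\cosh\tau$ gives $\int_1^\infty(x-v)^2dx=1/3$. By dominated convergence, $E$ contributes $\frac13mg(0)b+o(b)$ to \eqref{Rb}. Since $R(b)/b=\pi g(0)/2+O(b^2)$, formula \eqref{kc0} shows that the other terms contribute $1/\kappa_c+mg(0)b+o(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Choose $b_*<1/(4m)$ such that $\mathcal R(b)/b>1/\kappa_c$ on $(0,b_*]$, and put $\kappa_*=b_*/\mathcal R(b_*)<\kappa_c$. Each root of $\mathcal R(b)/b=1/\kappa$ gives a partially locked state. For $\kappa>\kappa_*$ there is a root $b>b_*$. For $\kappa_*<\kappa<\kappa_c$ there is another in $(0,b_*)$. It must tend to zero as $\kappa\uparrow\kappa_c$, and Lemma \ref{L6.1} gives the asymptotics in (ii).

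Conversely, consider a partially locked state with $b\le b_*$. By Lemma \ref{L2.1}(iii), its profile is the indicator of $|\nu-\nu_0|<b$. Let $S(x)$ be the mean of $\sin\theta$ at torque $x$. It is odd, and positive for $x>0$ by Lemma \ref{L2.1}(ii). Since $\int\sin\theta\,dF_*=0$, we have $\int_0^\infty S(x)(g(\nu_0+x)-g(\nu_0-x))\,dx=0$. By \eqref{uni} and symmetry, $\nu_0=0$. Thus $1/\kappa=\mathcal R(b)/b>1/\kappa_c$, which completes (i).
\end{proof}

\subsection{Persistence under noise}
Assume the hypotheses of Theorem \ref{T4}, and let $r=r_0(\kappa)$ and $b=\kappa r$. Since $R(b_1)/b_1>1/\kappa$, we have $b>b_1$. Hence
\begin{equation}\label{norun}
m\nu^2<\sqrt{b^2-\nu^2}\qquad\text{for }|\nu|\le\ell .
\end{equation}
For a continuous function $\zeta$, let $X_t=(\theta,\omega)$ solve \eqref{frame} with the noise $\sqrt{2\sigma}\,\dot B$ added and with initial law $F^{in}$. Let $\bar X_t$ solve \eqref{frame} without noise, with the same $\nu$, starting from $(\theta_s(\nu),0)$.

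\begin{lemma}\label{L6.2}
There are $\delta_1>0$ and a function $\eta(\varepsilon)$, tending to $0$ as $\varepsilon\to0$, such that the following holds. If $\sup|\zeta|\le\delta_1$, and $\sigma$ and $F^{in}$ are as in Theorem \ref{T4}(ii), then
\[ \sup_{t\ge0}\bbe\min\{1,\operatorname{dist}(X_t,\bar X_t)\}\le\eta(\varepsilon), \]
where the distance is taken in $\bbt\times\bbr$.
\end{lemma}
\begin{proof} See Appendix \ref{app}. \end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
(i) Since $b>\ell$, the fully locked state is separated, with $r=r_L$ and $K=K^{lock}$. Apply Lemma \ref{L5.1} with $G=g_b$, and then Theorem \ref{T4.1}.

(ii) Define $\gamma$ and $\zeta$ as in Section \ref{sec:4}; they are deterministic. Put $\mathcal Z(T)=\sup_{t\le T}|\zeta|$. While $\mathcal Z(T)$ is small, the argument of Estimate A, carried out in $L^\infty$, shows that the mean of $e^{i\theta}$ for $\bar X$ is $r+\kappa K*\zeta+O(\mathcal Z^2)$. By Lemma \ref{L6.2}, applied to $\zeta(\min(t,T))$, this mean differs from $r+\zeta$ by at most $2\eta(\varepsilon)$ on $[0,T]$. Now \eqref{PW} with $q=\infty$ gives $\mathcal Z\lesssim\eta(\varepsilon)+\mathcal Z^2$. Since $\mathcal Z(0)\le2\eta(\varepsilon)$, continuity yields $\mathcal Z(\infty)\lesssim\eta(\varepsilon)$ for small $\varepsilon$.

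(iii) By dominated convergence in \eqref{kc}, $\kappa_c(m,\sigma)\to\kappa_c(m,0)$ as $\sigma\to0$, so Theorem \ref{T2} applies. For the uniform density on $[-\ell,\ell]$, put $\varphi=\arctan(1/(m\ell))\in(0,\pi/2)$. The exact formula in \eqref{kc0} gives $\kappa_c=2\ell/\varphi$. Also $b_1=\ell/\sin\varphi$ and $R(b_1)\ge\pi/4$. Thus
\[ \frac{\kappa_1}{\kappa_c}\le\frac{2\varphi}{\pi\sin\varphi}<1 . \]
If $2\ell g(0)\to1$, then $g$ tends to the uniform density in $L^1$. So $\kappa_1$ and $\kappa_c$ tend to these values.
\end{proof}

\section{Conclusion}\label{sec:7}
For large inertia, the noiseless Kuramoto-Sakaguchi equation has a stable incoherent state and stable partially locked states over an interval of couplings that is asymptotically optimal. The limit $r^\infty$ therefore depends on the initial data, and it takes a continuum of values on stable states. The transition is discontinuous for every positive inertia, and for nearly uniform frequencies the bistability survives small noise.

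Three problems remain open. The first is the stability of states that are not separated, which include the large states of Theorem \ref{T3} when $g>0$ everywhere. The second is to allow perturbations that carry a small mass across the separatrices of the pendulum. The third is bistability for all time with $\sigma>0$ and Gaussian or Lorentzian frequencies, where the noise slowly changes the locking profile.

\appendix
\section{Proof of Lemma \ref{L6.2}}\label{app}

\noindent$\bullet$ (Step A: every trajectory of \eqref{P} tends to an equilibrium): We use a comparison curve, a classical device for the pendulum \cite{H}. The energy $\frac m2\omega^2-\nu\theta-b\cos\theta$ has derivative $-\omega^2$, and $\omega$ is bounded. For $\nu=0$ the claim follows from LaSalle's principle on the cylinder. For $0<\nu\le\ell$, the energy bounds the lifted phase from below, so it suffices to bound it from above.

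Let $\theta_u=\pi-\theta_s$ be the saddle. Define a $2\pi$-periodic function $H$ by $H(\theta_u+2\tau)=A\sin\tau$ for $0\le\tau\le\pi$, where $mA^2=4b\cos\theta_s$. By \eqref{norun}, $A>2\nu$. Since $\nu-b\sin(\theta_u+2\tau)=2b\cos(\tau-\theta_s)\sin\tau$,
\[ mHH'+H-(\nu-b\sin\theta)=(A-2\nu\sin\tau)\sin\tau>0,\qquad0<\tau<\pi . \]
So nonconstant trajectories cross the curve $\omega=H(\theta)$ only downwards. Suppose that $\theta$ first reaches $\theta_u+2\pi n>\theta(0)$ at time $t_n$. Then $\omega(t_n)>0=H$, and hence $\omega>H(\theta)$ on all of $[0,t_n]$. Each full turn in this period changes $\frac m2\omega^2$ by $\int(\nu-\omega)\,d\theta<2\pi\nu-4A<0$. This bounds $n$. It follows that the basin of the sink is open and dense, because its complement is the stable manifold of the saddle.

\medskip
\noindent$\bullet$ (Step B: escape): Write $\xi=\sqrt{2\sigma}B$. The pair $(\theta,\omega-\xi/m)$ solves an ordinary differential equation with a globally Lipschitz field. On bounded time intervals, $X$ is therefore Lipschitz in its initial point, in $\nu$, and in $\zeta$ and the noise increments measured in the supremum norm.

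Take a quadratic Lyapunov function for the linearization at the sink, continuous in $\nu$, and let $U=U_\nu$ be a small closed sublevel ellipse. For small $\sup|\zeta|$, noiseless trajectories in the doubled ellipse $2U$ approach each other exponentially. For $\zeta=\xi=0$, the time-one map sends $U$ into a smaller ellipse. So there is $\delta_2>0$ with the following property: if $|\zeta|$ and the noise increments are at most $\delta_2$ on a unit time interval, a trajectory starting in $U$ stays in $2U$ and ends in $U$. The condition on the noise fails with probability at most $2e^{-c_2/\sigma}$, where $c_2=\delta_2^2/4$.

\medskip
\noindent$\bullet$ (Step C: return): Let $|\zeta|\le1$. The force is then bounded. Hence there is $L$ such that $\bbp(|\omega_t|>L)\le\varepsilon+\sigma/m\le C\varepsilon$ for all $t$.

Start from any point with $|\omega|\le L$ and $|\nu|\le\ell$, and take $\zeta=0$. Adding a small polynomial $\alpha_1t^2+\alpha_2t^3$ to the noiseless phase on $[0,1]$ moves the endpoint in any chosen direction. By Step A, we can move it into the basin of the sink. The modified path solves the equation with $\xi$ replaced by a function $h$, which we take constant for $t\ge1$, and we can arrange that $\int\dot h^2\,dt\le2c_2$.

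By compactness, there are finitely many such $h$ and an integer $T_0$ such that every starting point is brought into $\frac12U$ at time $T_0$ by one of them. So there is $\delta_1\le\min(1,\delta_2)$ such that $X_{T_0}\in U$ whenever $|\zeta|\le\delta_1$ and $|\xi-h|\le\delta_1$ on $[0,T_0]$. By the Cameron-Martin formula and the symmetry of $B$, the latter event has probability at least
\[ \bbp\Big(\sup_{[0,T_0]}|\xi|\le\delta_1\Big)\exp\Big(-\frac1{4\sigma}\int\dot h^2\,dt\Big)\ge\pi_\sigma:=\frac12e^{-c_2/2\sigma} \]
for small $\sigma$.

\medskip
\noindent$\bullet$ (Step D: conclusion): Let $q_n=\bbp(X_{nT_0}\notin U)$, so that $q_0\le\varepsilon$ for small $\varepsilon$. By the Markov property and Steps B and C,
\[ q_{n+1}\le q_n+2T_0e^{-c_2/\sigma}-\pi_\sigma(q_n-C\varepsilon). \]
By induction, $q_n\le C\varepsilon+4T_0e^{-c_2/2\sigma}\lesssim\varepsilon$ for all $n$.

Fix $S>0$. For $t\ge S$, choose $n\ge0$ with $S\le t-nT_0\le S+T_0$. By Step B, $\bar X$ stays in $2U$. If $X_{nT_0}\in U$, its noiseless continuation also stays in $2U$, and at time $t$ it is within $Ce^{-cS}$ of $\bar X_t$. The noise moves this continuation by at most $C_S\sqrt\sigma$ in expectation. For $t\le S$ we use the closeness of the initial data instead. In both cases
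\[ \bbe\min\{1,\operatorname{dist}(X_t,\bar X_t)\}\le Ce^{-cS}+C_S\sqrt\varepsilon . \]
We let $\eta(\varepsilon)$ be the infimum of the right side over $S$. \qed

\end{document}
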